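\documentclass[11pt]{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{enumitem,algorithm,algpseudocode,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\m}{\mathbf}
\newcommand{\tran}{\mathsf{T}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Null}{\operatorname{Null}}
\newcommand{\Range}{\operatorname{Range}}
\newcommand{\vol}{\operatorname{vol}}
\let\epsilon\varepsilon

\title{Exact solution of arbitrary linear systems\\ with $m^{1-o(1)}$ randomly located corruptions}
\author{Claude}
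\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study overdetermined systems of $m$ linear equations in which a random set of measurements is replaced by arbitrary values. We show that if the matrix keeps full rank when a small constant fraction of its rows is deleted at random, then a polynomial-time algorithm recovers the solution exactly from $m^{1-o(1)}$ corruptions. The matrix may be almost square, highly coherent and exponentially ill-conditioned. The corrupted values may be adversarial, and no equation needs to be known to be reliable. In particular, the result applies to every $m\times n$ rational matrix with rows in general position and $m\ge 1.01n$. The number of corruptions is optimal up to the factor $m^{o(1)}$. The proof finds an inner product in which all near-dependencies among small sets of equations are confined to a graph of low degree, and then alternates a linear program with local searches in this graph.
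\end{abstract}

\section{Introduction}\label{sec:intro}

Linear systems $\m A\m x=\m b$ assembled from measured data often contain a few equations that are grossly wrong. If the system is overdetermined, the remaining equations may still determine the solution. The computational task is to find out which equations these are.

Efficient methods are available when $\m A\in\R^{m\times n}$ resembles a Gaussian matrix. They include $\ell_1$ minimization~\cite{CT05} and the quantile randomized Kaczmarz method~\cite{HNRS22}. Lok and Rebrova~\cite{LR24} showed that the latter can also handle almost-square systems when its iterates are constrained by a large block of equations known to be correct. Their proof requires a Gaussian-like matrix, although their experiments succeed on structured problems from tomography and differential equations. They also propose learning the trusted block from the data. This leads to a basic question: \emph{which matrices allow the correct equations to be identified efficiently, with no external knowledge?}

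One condition is necessary: the matrix must keep full rank after the corrupted rows are removed. This condition is purely algebraic, whereas the usual recovery guarantees involve singular values of submatrices or angles between rows. Over finite fields it is not believed to be enough, since decoding a general linear code from random errors is a standard hard problem in cryptography~\cite{Ale03}.

In this paper, we show that over the real numbers \emph{a rank condition alone suffices for polynomial-time recovery from an almost linear number of randomly located corruptions}.

\subsection{Setup and notation}

We are given $\m A\in\Q^{m\times n}$ and $\widetilde{\m b}=\m A\m x^*+\m e\in\Q^m$, where the corruption vector $\m e$ is supported on an unknown set $S\subseteq[m]$. Running times count bit operations. A subset of $[m]$ is \emph{$p$-random} if it contains each index independently with probability $p$. We say that $\m A$ is \emph{$p$-erasure tolerant} if deleting a $p$-random set of rows leaves a matrix of rank $n$ with probability at least $1/2$.

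Let $\m H$ be an integer matrix with $r=m-n$ rows and $\Null(\m H)=\Range(\m A)$, and denote its columns by $\m h_1,\dots,\m h_m$. The vector $\m y\coloneqq\m H\widetilde{\m b}=\m H\m e$ is known. We call $D\subseteq[m]$ \emph{independent} if the columns $(\m h_j)_{j\in D}$ are linearly independent. This holds exactly when $\m A$ keeps rank $n$ after the rows in $D$ are deleted. We write $V_D$ for the span of these columns and $\m P_D$ for the orthogonal projector onto $V_D$. For $\m z\in\R^m$, the vector $\m z_D\in\R^m$ equals $\m z$ on $D$ and zero elsewhere. The Euclidean and spectral norms are denoted by $\norm{\cdot}$.

\subsection{Methods and main results}

\subsubsection{Recovery without conditioning assumptions}

\begin{theorem}\label{thm:main}
There exist an absolute constant $C_0$ and a randomized algorithm with the following property. Let $p\in(0,1]$ and $\epsilon\in(0,1/2]$ be rational numbers with
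\begin{equation}\label{eq:range}
\log(2/p)\le\epsilon^{C_0}\log m .
\end{equation}
Suppose that $\m A\in\Q^{m\times n}$ is $p$-erasure tolerant and that $S$ is $\beta$-random with $\beta\le m^{-\epsilon}$. Then, with probability at least $1-m^{-\epsilon/10}$ over $S$ and the coins of the algorithm, the following holds simultaneously for all $\m x^*\in\Q^n$ and all $\m e\in\Q^m$ supported on $S$: on input $(\m A,\m A\m x^*+\m e,p,\epsilon)$, the algorithm returns $\m x^*$.

The running time is bounded by a polynomial in the length of the input whose degree is an absolute constant.
\end{theorem}

The corrupted values may depend on $\m A$, $\m x^*$ and $S$, and may have any signs and magnitudes. The conditioning of $\m A$ enters only through its bit length, and only in the running time.

Since $\epsilon$ may tend to zero, the theorem corrects $m^{1-o(1)}$ corruptions whenever $p=m^{-o(1)}$. The main example is the following.

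\begin{corollary}\label{cor:mds}
There is an absolute constant $c>0$ such that the following holds for each fixed $\delta>0$. If $m\ge(1+\delta)n$ and every $n$ rows of $\m A\in\Q^{m\times n}$ are linearly independent, then randomly located corruptions of arbitrary values, at rate
\[
\beta\le\exp\bigl(-C_\delta(\log m)^{1-c}\bigr),
\]
can be corrected in polynomial time with probability $1-o(1)$. Here $C_\delta$ depends only on $\delta$.
\end{corollary}

\begin{proof}
By Markov's inequality, $\m A$ is $p$-erasure tolerant for $p=(m-n)/(2m)$. Put $c=1/C_0$, and apply Theorem~\ref{thm:main} with $\epsilon$ between $(\log(2/p)/\log m)^{c}$ and twice this value.
\end{proof}

In the language of coding theory, every maximum distance separable code over $\Q$ whose rate is bounded away from one can be decoded efficiently from $m^{1-o(1)}$ random errors.

\begin{remark}[External knowledge]
Suppose that the equations in $I_0$ are known to be correct, and let $I_1=[m]\setminus I_0$. Write $\m x^*=\m x^0+\m N\m x'$, where $\m x^0$ solves the trusted block and the columns of $\m N$ form a rational basis of its null space. Theorem~\ref{thm:main} can then be applied to $\m A_{I_1}\m N$, with $|I_1|$ in place of $m$. Thus, as in~\cite{LR24}, trusted equations weaken the hypothesis: only deletions within $I_1$ have to be tolerated.
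\end{remark}

\begin{remark}[Scope]
Theorem~\ref{thm:main} does not reach a constant fraction of corruptions, and it requires random locations. For Gaussian-like matrices, \cite{CT05,HNRS22,LR24} are stronger in both respects. Our algorithm is not a row-action method, its constants are far too large for practical use, and we do not treat additional dense noise.
\end{remark}

\subsubsection{The decoder}

The difficulty comes from near-dependencies. If $\m h_i$ and $\m h_j$ are almost parallel, then opposite corruptions at $i$ and $j$ almost cancel. Their contribution to $\m y$ points in a direction that may be unrelated to either column, and it can be arbitrarily small. When a constant fraction of the columns come in such pairs, $S$ typically contains a pair as soon as $|S|\gg\sqrt m$. Larger sets of columns can cancel in the same way, at many different scales.

Our method, summarized in Algorithm~\ref{alg:main}, has three ingredients.
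\begin{enumerate}[label=(\roman*)]
\item We change the inner product on $\R^r$ so that the span of a random set of columns has small expected overlap with every fixed direction. We then construct a graph $\Gamma$ on $[m]$ of low degree such that small, non-adjacent sets of columns span almost orthogonal subspaces.
\item We represent the residual using bases for the spans of small connected sets. A linear program estimates its local parts. A null space property shows that these estimates are accurate near $S$, and the objective function suppresses false signals far from $S$.
\item We locate isolated regions of $\Gamma$ where the estimates are large, and refit each region with a few columns. This keeps the estimate of $\m e$ locally sparse, and halves the error bound.
\end{enumerate}
At termination, the algorithm has found exactly the set of correct equations.

\begin{algorithm}[!htb]
\caption{Decoding by local refitting}\label{alg:main}
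\begin{algorithmic}[1]
\Procedure{Decode}{$\m A,\widetilde{\m b},p,\epsilon$}
\State compute $\m H$ and replace it by $\m G\m H$ \Comment{Lemma~\ref{lem:position}}
\State construct the graph $\Gamma$ and the matrices $\m U,\m K$ \Comment{Sections~\ref{sec:graph}, \ref{sec:atoms}}
\State $\m y=\m H\widetilde{\m b}$, \ $Z=\emptyset$, \ $\m z=\m 0$, \ $E=m4^{B}$ \Comment{$B$ is the bit bound in Section~\ref{sec:final}}
\While{$E>4^{-B-1}$}
\State solve the linear program~\eqref{eq:lp} and form the regions \Comment{Section~\ref{sec:iteration}}
\State refit each region by~\eqref{eq:fit} to update $(Z,\m z)$
\State round $\m z$ as in Section~\ref{sec:final} and set $E=E/2$
\EndWhile
\State $I=\{j:|z_j|<2^{-B-1}\}$ \Comment{Learned set of trusted equations}
\State \textbf{return} the solution of $\m a_j^{\tran}\m x=\widetilde b_j$, $j\in I$ \Comment{$\m a_j^\tran$ is row $j$ of $\m A$}
\EndProcedure
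\end{algorithmic}
\end{algorithm}

\subsection{Organization}

Section~\ref{sec:related} reviews earlier work. Section~\ref{sec:pre} analyzes the preprocessing, which does not use the measurements. Section~\ref{sec:dec} gives a deterministic condition on $S$ for convergence, verifies it for random sets, and proves Theorem~\ref{thm:main}. Section~\ref{sec:conclusion} lists open problems.

\section{Related works}\label{sec:related}

\paragraph{Quantile-based Kaczmarz methods}
QuantileRK was introduced in~\cite{HNRS22}. Steinerberger~\cite{Ste23} gave a deterministic condition for its convergence in terms of the least singular values of row submatrices, which was adapted to constrained iterations in~\cite{LR24}. Later variants maintain lists of trusted rows~\cite{SHR26} or average several updates~\cite{SR26}. The spectral quantities used in this line of work can be arbitrarily poor for the matrices in Corollary~\ref{cor:mds}.

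\paragraph{Corrupted systems with arbitrary matrices}
Finding a largest consistent subsystem is NP-hard in the worst case~\cite{AK95}. Guessing a set of correct equations, as in information set decoding~\cite{Pra62}, handles $O(\log m)$ corruptions in polynomial time in the setting of Corollary~\ref{cor:mds}. The subspace recovery algorithm of Hardt and Moitra~\cite{HM13} tolerates a fraction of order $1/n$ for data in general position. Diakonikolas, Park and Tzamos~\cite{DPT21} obtain exact recovery from a constant fraction of randomly located corruptions by combining radial isotropy with $\ell_1$ minimization. They use $\widetilde O(n^3)$ equations, so their result concerns very tall systems.

\paragraph{Sparse recovery on random supports}
Recovering $\m e$ from $\m H\m e$ is a sparse recovery problem. Classical results at nearly linear sparsity for deterministic dictionaries assume incoherence and random signs~\cite{Tro08}. The closest work to ours is that of Chandrasekaran, Meka and Stavropoulos~\cite{CMS25}, who showed that a random support makes sparse regression tractable for every design matrix. They bound the prediction error and allow noise and very wide matrices. For sparsity $k$, their preconditioner sets aside about $k^2$ exceptional columns, and they show that this is necessary for preconditioners of their type. In our setting this is a barrier at $k\approx\sqrt m$. We are not aware of an earlier polynomial-time algorithm that recovers $\m e$ exactly beyond this barrier under a rank assumption alone.

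\paragraph{Techniques}
Lemma~\ref{lem:position} is a version for subspaces of the radial isotropic position of Barthe and Forster~\cite{Bar98,For02}, and its proof follows the potential argument of operator scaling~\cite{GGOW18}. Lemma~\ref{lem:disjoint} is in the spirit of the Katz--Trevisan bound for locally decodable codes~\cite{KT00}. We handle adversarial signs with the contraction principle, as in Talagrand's work on subspaces of $L_1$~\cite{Tal90}. Treating isolated clusters of errors separately is familiar from decoders for topological codes~\cite{BH13}. There the geometry is given, whereas here it has to be extracted from an arbitrary matrix.

\section{Analysis of the preprocessing}\label{sec:pre}

Throughout, we assume the hypotheses of Theorem~\ref{thm:main} and set
\begin{equation}\label{eq:params}
t=\lceil5/\epsilon\rceil,\quad \tau=t^{-C_1},\quad \tau_0=\frac{\tau}{8t},\quad \theta=\frac{\tau_0^2}{8t},\quad q=\frac{p\theta^2}{64},\quad \eta=\frac{q^{4t}}{8t}.
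\end{equation}
The integer $C_1\ge4$ is an absolute constant that is fixed in Lemma~\ref{lem:contract}, and $C_0$ is chosen sufficiently large afterwards. Note that $t\ge10$, and that~\eqref{eq:range} gives $1/\eta\le m$.

The preprocessing estimates polynomially many expectations of bounded random variables, each to inverse polynomial accuracy. We use fresh samples for each one. By Hoeffding's inequality, polynomially many samples make all the estimates accurate with probability at least $1-1/m$. We condition on this event.

\subsection{An isotropic position for random sets of columns}

\begin{lemma}\label{lem:thin}
For each integer $k\ge1$, a $(p/k)$-random set is dependent with probability at most $1/k$.
\end{lemma}

\begin{proof}
Let $\pi$ be this probability. The union of $k$ independently drawn $(p/k)$-random sets can be coupled to lie inside a $p$-random set. Hence $(1-\pi)^k\ge1/2$, and so $\pi\le(\log2)/k$.
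\end{proof}

\begin{lemma}\label{lem:position}
In polynomial time one can compute an invertible rational matrix $\m G$ such that, after $\m H$ is replaced by $\m G\m H$, a $q$-random set $T$ satisfies
\begin{equation}\label{eq:iso}
\E\,\m P_T\preceq\theta\m I .
\end{equation}
\end{lemma}

\begin{proof}
For each $T$, let $\m B_T$ consist of a maximal independent subset of the columns in $T$ of the original integer matrix. Write $\vol(\m B)=\det(\m B^\tran\m B)^{1/2}$, with value one for the empty matrix. For invertible $\m G$ with $\norm{\m G}\le1$, define
\[
\Phi(\m G)=\E\log\vol(\m G\m B_T)-\frac\theta4\log|\det\m G| .
\]

\textbf{Step 1: The potential is nonnegative.}
If $\m B$ is an integer matrix with independent columns, then $\vol(\m B)\ge1$. All singular values of $\m G$ are at most one, so
\begin{equation}\label{eq:vol}
\vol(\m G\m B)\ge|\det\m G| .
\end{equation}
Let $L=8/\theta$. Draw disjoint sets $T_1,\dots,T_L$ by placing each index in each $T_l$ with probability $q$. Their union is $(p\theta/8)$-random, so it is dependent with probability at most $\theta/8$ by Lemma~\ref{lem:thin}.

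If the union is independent, then Fischer's determinant inequality and~\eqref{eq:vol} give $\prod_l\vol(\m G\m B_{T_l})\ge|\det\m G|$. Otherwise the product is still at least $|\det\m G|^L$. Since $\log|\det\m G|\le0$, we obtain
\[
L\,\E\log\vol(\m G\m B_T)\ge(1+L\theta/8)\log|\det\m G| .
\]
This says that $\Phi(\m G)\ge0$.

\textbf{Step 2: Decreasing the potential.}
Start from $\m G=\m I$, and let $\m P_T$ refer to the current matrix $\m G\m H$. Compute an estimate $\widehat{\m P}$ of $\E\,\m P_T$ with spectral error at most $\theta/8$. If $\widehat{\m P}\preceq\frac78\theta\m I$, then~\eqref{eq:iso} holds and we stop.

Otherwise, rounding an approximate top eigenvector gives a rational vector $\m u$, with $O(\log m)$ bits per entry, such that $\widehat{\m u}=\m u/\norm{\m u}$ satisfies $\widehat{\m u}^\tran\widehat{\m P}\widehat{\m u}\ge\frac34\theta$. Then $\E\norm{\m P_T\widehat{\m u}}^2\ge\frac58\theta$. Replace $\m G$ by $(\m I-\frac12\widehat{\m u}\widehat{\m u}^\tran)\m G$. This halves the determinant and multiplies $\vol(\m G\m B_T)^2$ by $1-\frac34\norm{\m P_T\widehat{\m u}}^2$. Therefore $\Phi$ changes by at most
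\[
-\frac38\cdot\frac58\,\theta+\frac{\theta}{4}\log2\le-\frac\theta{20}.
\]
Since $\Phi(\m I)$ is polynomially bounded, there are polynomially many steps. Each adds polynomially many bits to $\m G$.
\end{proof}

From now on, $\m H$ denotes the transformed matrix. The independent sets are unchanged. Although~\eqref{eq:iso} concerns random sets, it controls every family of disjoint small sets.

\begin{lemma}\label{lem:disjoint}
If $D_1,\dots,D_\ell\subseteq[m]$ are pairwise disjoint, then $\sum_iq^{|D_i|}\m P_{D_i}\preceq\m I$.
\end{lemma}

\begin{proof}
Let $\lambda$ be the largest eigenvalue of the sum, with unit eigenvector $\m u$. For a $q$-random set $T$, let $\m v=\sum_{i:D_i\subseteq T}\m P_{D_i}\m u\in V_T$. The events $D_i\subseteq T$ are independent, so $\E\ip{\m u}{\m v}=\lambda$ and $\E\norm{\m v}^2\le\lambda^2+\lambda$. For every $\alpha$, expanding $\norm{\m P_T\m u-\alpha\m v}^2\ge0$ gives
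\[
\norm{\m P_T\m u}^2\ge2\alpha\ip{\m u}{\m v}-\alpha^2\norm{\m v}^2 .
\]
Take expectations with $\alpha=1/(1+\lambda)$. By~\eqref{eq:iso}, $\lambda/(1+\lambda)\le\theta\le1/2$, and hence $\lambda\le1$.
\end{proof}

\subsection{The interaction graph}\label{sec:graph}

We first show that all small sets correlated with a given one can be intercepted by a short list of indices.

\begin{lemma}\label{lem:hit}
Given $X\subseteq[m]$ with $|X|\le4t$, one can compute in polynomial time a set $J(X)$ of size at most $18/(q\eta^2)$ that meets every $Y$ with $|Y|\le4t$ and $\norm{\m P_X\m P_Y}>\tau_0$.
\end{lemma}

\begin{proof}
Let $f(T)$ be the indicator of $\norm{\m P_X\m P_T}>\tau_0$, which is an increasing function of $T$. For $q$-random $T$, Markov's inequality and~\eqref{eq:iso} give
\[
\E f(T)\le\tau_0^{-2}\,\E\operatorname{tr}(\m P_X\m P_T)\le4t\theta/\tau_0^2=1/2 .
\]
Let $I_j=\E[f(T\cup\{j\})-f(T\setminus\{j\})]$. The inner product of $f$ with the standardized indicator of $j\in T$ equals $\sqrt{q(1-q)}\,I_j$. Bessel's inequality therefore gives $\sum_jI_j^2\le2/q$.

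Suppose that $Y=\{j_1,\dots,j_k\}$ is as in the statement, so that $f(T\cup Y)=1$ for all $T$. Add its elements to $T$ one at a time. The set $T\cup\{j_1,\dots,j_{i-1}\}$ has the law of $T$ conditioned on an event of probability $q^{i-1}$. Hence the $i$th addition increases the expectation of $f$ by at most $q^{-4t}I_{j_i}$. The total increase is at least $1/2$, so some $j\in Y$ has $I_j\ge\eta$.

Estimate every $I_j$ to within $\eta/3$, and let $J(X)$ contain the indices whose estimate is at least $2\eta/3$. It contains every $j$ with $I_j\ge\eta$. Each of its members has $I_j\ge\eta/3$, which gives the size bound.
\end{proof}

For $j\in[m]$, consider all sets of size at most $4t$ that can be grown from $\{j\}$ by repeatedly replacing the current set $X$ with $X\cup\{i\}$, where $i\in J(X)\setminus X$. Let $N_j$ be the union of these sets. The \emph{interaction graph} $\Gamma$ joins distinct indices $i$ and $j$ when both $i\in N_j$ and $j\in N_i$. Its degree is at most
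\[
\Delta\coloneqq4t\bigl(1+18/(q\eta^2)\bigr)^{4t}.
\]
Distances, balls and diameters refer to $\Gamma$. Connectedness and components of a set refer to the subgraph that it induces.

\begin{lemma}\label{lem:graph}
If $|D|,|D'|\le2t$ and $\dist(D,D')\ge2$, then $\norm{\m P_D\m P_{D'}}\le\tau$.
\end{lemma}

\begin{proof}
Suppose otherwise. Since $\tau=8t\tau_0$, there are $F\subseteq D$ and $F'\subseteq D'$ with
\[
\norm{\m P_F\m P_{F'}}>2\tau_0k,\qquad k\coloneqq|F|+|F'| .
\]
Choose such a pair with $k$ minimal, and put $W=F\cup F'$. Both $F$ and $F'$ are nonempty.

We claim that $\norm{\m P_X\m P_{W\setminus X}}>\tau_0$ for every nonempty proper subset $X$ of $W$. If this fails for $X$, split $\m v\in V_F$ as $\m v_1+\m v_2$, with $\m v_1\in V_{F\cap X}$ and $\m v_2\in V_{F\setminus X}$. Split $\m v'\in V_{F'}$ in the same way. Then $\norm{\m v}^2\ge(1-\tau_0)(\norm{\m v_1}^2+\norm{\m v_2}^2)$, and similarly for $\m v'$. By minimality of $k$,
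\begin{align*}
|\ip{\m v}{\m v'}|
&\le2\tau_0(k-1)\bigl(\norm{\m v_1}\norm{\m v_1'}+\norm{\m v_2}\norm{\m v_2'}\bigr)
+\tau_0\bigl(\norm{\m v_1}\norm{\m v_2'}+\norm{\m v_2}\norm{\m v_1'}\bigr)\\
&\le\frac{(2k-1)\tau_0}{1-\tau_0}\norm{\m v}\norm{\m v'}
\le2\tau_0k\norm{\m v}\norm{\m v'},
\end{align*}
where we used $2k\tau_0\le1$. This contradicts the choice of $F,F'$ and proves the claim.

By the claim and Lemma~\ref{lem:hit}, $W$ can be grown from each of its elements. Hence $W$ is a clique of $\Gamma$, which contradicts $\dist(D,D')\ge2$.
\end{proof}

\subsection{Atoms and the local Gram matrix}\label{sec:atoms}

For each connected set $D$ with $|D|\le2t$, compute a rational orthogonal basis of $V_D$ whose vectors have norms in $[1/2,1]$. We call these vectors \emph{atoms}, and index them by a set $\mathcal A$. An index $a\in\mathcal A$ specifies its set $D_a$, its vector $\m u_a$, and a \emph{location} $o_a\in D_a$ chosen arbitrarily. Let $\m U$ have columns $\m u_a$, and define the \emph{local Gram matrix} $\m K$ by
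\[
K_{ab}=\begin{cases}\ip{\m u_a}{\m u_b}&\text{if }\dist(D_a,D_b)\le1,\\0&\text{otherwise.}\end{cases}
\]

For $\m v\in V_D$, let $[\m v]_D\in\R^{\mathcal A}$ be its coefficient vector in the basis attached to $D$. With $\kappa\coloneqq4t$, orthogonality gives
\begin{equation}\label{eq:basis}
\norm{[\m v]_D}_1\le\kappa\norm{\m v},\qquad
\norm{\m v}\le\kappa\max_{a:D_a=D}|\ip{\m u_a}{\m v}| .
\end{equation}
Next, suppose that $X_1,X_2,\dots$ are the components of a set of size at most $2t$, and that $\m v_i\in V_{X_i}$. Lemma~\ref{lem:graph} gives $\norm{\sum_i\m v_i}^2\ge(1-2t\tau)\sum_i\norm{\m v_i}^2$, and so
\begin{equation}\label{eq:riesz}
\sum_i\norm{\m v_i}\le\kappa\Bigl\lVert\sum_i\m v_i\Bigr\rVert .
\end{equation}

We collect the remaining size bounds in one parameter. Put
\[
N=\bigl(1+(\Delta+1)^{200t^2}\bigr)^{2t},\qquad Q=\lceil2tN/\eta\rceil .
\]
A ball of radius $200t^2$ has at most $N$ subsets of size at most $2t$. In particular, it has at most $Q$ vertices, and at most $Q$ atoms are located in any ball of radius $12t$. Each connected set of size at most $2t$ meets fewer than $N$ others, so these sets can be partitioned greedily into $N$ families of disjoint sets. Applying Lemma~\ref{lem:disjoint} to each family gives
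\begin{equation}\label{eq:frame}
\sum_{a\in\mathcal A}\ip{\m u_a}{\m v}^2\le Nq^{-2t}\norm{\m v}^2\le Q\norm{\m v}^2\qquad\text{for all }\m v\in\R^r .
\end{equation}

By~\eqref{eq:params}, $\log Q\le t^{C_2}\log(2/p)$ for a constant $C_2$ depending only on $C_1$. Thus, for $C_0$ large enough, \eqref{eq:range} implies
\begin{equation}\label{eq:Q}
\max\{1/\tau,\ 1/p,\ \log m\}\le m^{\epsilon/100},\qquad Q\le m^{\epsilon/100}.
\end{equation}
For the bound on $\log m$, note that~\eqref{eq:range} forces both $\log m\ge2^{C_0}\log2$ and $\epsilon\log m\ge\frac12\sqrt{\log m}$. In particular, $m^\epsilon$ exceeds any given absolute constant once $C_0$ is large enough.

It follows from~\eqref{eq:Q} that $|\mathcal A|\le mQ\le m^2$, and that $\Gamma$, $\m U$ and $\m K$ are computed in polynomial time with an absolute exponent.

\section{Analysis of the decoder}\label{sec:dec}

\subsection{One iteration}\label{sec:iteration}

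A \emph{state} is a pair $(Z,\m z)$ with the following properties: $\m z\in\R^m$ is supported on $Z$, every ball of radius $2t$ contains at most $t$ elements of $Z$, and every component of $Z$ is independent. Given a state and an error bound $E>0$, an iteration performs three operations.

\medskip\noindent\textbf{Local readings.}
A \emph{packing} is a nonnegative vector $\boldsymbol\pi\in\R^{\mathcal A}$ whose total weight on the atoms located in any ball of radius $4t$ is at most one. Define
\[
\norm{\m g}_*=\max_{\boldsymbol\pi\text{ a packing}}\sum_a\pi_a|g_a|
=\min\Bigl\{\sum_js_j:\ \m s\ge\m 0,\ \sum_{j:\dist(j,o_a)\le4t}s_j\ge|g_a|\ \text{ for all }a\Bigr\},
\]
where the second equality is linear programming duality. Let $\m c=\sum_Y[\m H\m z_Y]_Y$, summed over the components $Y$ of $Z$. Solve the linear program
\begin{equation}\label{eq:lp}
\min_{\m w\in\R^{\mathcal A}}\norm{\m K(\m c+\m w)}_*\quad\text{subject to}\quad\m U\m w=\m y-\m H\m z,\quad\norm{\m w}_1\le\kappa E .
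\end{equation}
For an optimal $\m w$, put $\m g=\m K(\m c+\m w)$ and $\omega_j=\max\{|g_a|:j\in D_a\}$. Maxima over the empty set are zero.

\medskip\noindent\textbf{Regions.}
For $\mu>0$, divide $\{j:\omega_j\ge\mu\}$ into \emph{clusters}, by linking any two of its points that are at distance at most $30t$. A \emph{region} is a set that is maximal under inclusion among all clusters of diameter at most $100t^2$, over all $\mu>0$. Only $m$ values of $\mu$ need to be examined.

Two clusters within distance $30t$ of each other are nested, since the one with the larger threshold lies in the other. Hence \emph{distinct regions are at distance greater than $30t$}.

\medskip\noindent\textbf{Refitting.}
For a region $\Omega$, let $Z_\Omega$ be the union of the components of $Z$ at distance at most one from $\Omega$. For each atom with $D_a\subseteq\Omega$, define
\[
d_a=(\m K\m w)_a+\ip{\m u_a}{\m H\m z_{Z_\Omega}} .
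\]
Among all independent sets $F^\Omega\subseteq\Omega$ of size at most $t$ and all vectors $\m z^\Omega$ supported on $F^\Omega$, choose a pair minimizing
\begin{equation}\label{eq:fit}
\max_{a:D_a\subseteq\Omega}\bigl|d_a-\ip{\m u_a}{\m H\m z^\Omega}\bigr| .
\end{equation}
This takes at most $Q$ linear programs per region. The output is $Z^+=\bigcup_\Omega F^\Omega$ and $\m z^+=\sum_\Omega\m z^\Omega$. It is again a state, because the regions are far apart.

\subsection{A deterministic condition for convergence}

We call $S\subseteq[m]$ \emph{good} if it has the following properties.
\begin{enumerate}[label=\textbf{S\arabic*.},ref=S\arabic*]
\item\label{S1} Every ball of radius $200t^2$ contains at most $t$ elements of $S$.
\item\label{S2} The set $S$ is independent, and so is every connected set of size at most $2t$ that meets $S$.
\item\label{S3} For every $\m v\in\Null(\m U)$,
\[
\sum_{j\in S}\ \max_{a:\dist(o_a,j)\le12t}|(\m K\m v)_a|\le2t\tau\norm{\m v}_1 .
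\]
\end{enumerate}

Let $S$ be good, let $\m e$ be supported on $S$, and let $(Z,\m z)$ be a state. Every component of $S\cup Z$ has at most $2t$ elements. Indeed, a larger one would contain a connected set of size $2t+1$, which lies in a ball of radius $2t$. We measure the error by
\[
\operatorname{err}(Z,\m z)=\sum_W\norm{\m H(\m e-\m z)_W},
\]
where $W$ ranges over the components of $S\cup Z$.

\begin{lemma}\label{lem:contract}
Let $C_1$ be a sufficiently large absolute constant. If $S$ is good and $\operatorname{err}(Z,\m z)\le E$, then~\eqref{eq:lp} is feasible and $\operatorname{err}(Z^+,\m z^+)\le E/4$.
\end{lemma}

\begin{proof}
We write $x\lesssim y$ if $x\le t^Cy$ for an absolute constant $C$ that does not depend on $C_1$. It suffices to prove that $\operatorname{err}(Z^+,\m z^+)\lesssim\tau E$. The letter $W$ always denotes a component of $S\cup Z$, and $Y$ a component of $Z$.

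Put $\m r_W=\m H(\m e-\m z)_W$ and $\m w^*=\sum_W[\m r_W]_W$. By~\eqref{eq:basis}, $\m w^*$ is feasible for~\eqref{eq:lp}. Define
\[
\m g^*=\m K(\m c+\m w^*),\qquad\boldsymbol\nu=\m g-\m g^*=\m K(\m w-\m w^*).
\]
If $W$ does not meet $S$, then it is a component of $Z$, and its contributions to $\m c$ and $\m w^*$ cancel. Since components have diameter less than $2t$, it follows that
\begin{equation}\label{eq:support}
g^*_a=0\quad\text{whenever }\dist(o_a,S)>4t .
\end{equation}
Moreover, the atoms of $\m c+\m w^*$ inside $W$ add up to $\m H\m z_W+\m r_W=\m H\m e_W$, and all its other atoms are at distance at least two from $W$. Hence
\begin{equation}\label{eq:true}
g_a^*=\ip{\m u_a}{\m H\m e_W}\quad\text{whenever }D_a=W .
\end{equation}

\textbf{Step 1: The readings are accurate everywhere.}
For $j\in S$, let $f_j=\max\{|\nu_a|:\dist(o_a,j)\le12t\}$. Since $\m w-\m w^*\in\Null(\m U)$ has $\ell_1$ norm at most $2\kappa E$, property~\ref{S3} gives
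\[
\sum_{j\in S}f_j\lesssim\tau E .
\]
Call an atom \emph{far} if $\dist(o_a,S)>12t$. Let $\boldsymbol\pi$ be a packing that attains $\norm{\m g^*}_*$. By~\eqref{eq:support}, we may take it to be supported on atoms located within distance $4t$ of $S$. Let $\boldsymbol\pi'$ be any packing supported on far atoms. No ball of radius $4t$ contains locations of both kinds, so $\boldsymbol\pi+\boldsymbol\pi'$ is a packing. By optimality of $\m w$,
\[
\norm{\m g^*}_*\ge\norm{\m g}_*\ge\norm{\m g^*}_*-\sum_a\pi_a|\nu_a|+\sum_a\pi'_a|\nu_a| .
\]
The packing constraints on the balls centered at points of $S$ give $\sum_a\pi_a|\nu_a|\le\sum_{j\in S}f_j$. Therefore $\sum_a\pi_a'|\nu_a|\le\sum_{j\in S}f_j$ as well.

Now consider any list of atoms $a_1,a_2,\dots$ such that at most $k$ of them, counted with multiplicity, are located in any ball of radius $12t$. Those that are not far contribute at most $k\sum_jf_j$ to $\sum_i|\nu_{a_i}|$. Giving each far one the weight $1/k$ produces a packing. We conclude that
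\begin{equation}\label{eq:noise}
\sum_i|\nu_{a_i}|\lesssim k\tau E .
\end{equation}

\textbf{Step 2: Components outside the regions are negligible.}
Call $W$ \emph{lost} if it is not contained in any region. We show that
\begin{equation}\label{eq:lost}
\sum_{W\text{ lost}}\norm{\m H\m e_W}\lesssim\tau E .
\end{equation}
Let $W$ be lost with $\m H\m e_W\ne\m 0$. Choose $j_0\in W\cap S$, and put $\mu=\min_{j\in W}\omega_j$. By~\eqref{eq:basis} and~\eqref{eq:true}, there is an atom $a$ with $D_a=W$ such that
\[
\norm{\m H\m e_W}\le\kappa|g_a^*|\le\kappa(|g_a|+|\nu_a|)\le\kappa(\mu+|\nu_a|).
\]

Suppose that $\mu>0$. Then $W$ lies in a single cluster at threshold $\mu$. This cluster has diameter greater than $100t^2$, since otherwise it would lie in a region. It therefore contains a chain $j_0,j_1,\dots,j_\ell$, with steps of length at most $30t$, in which $j_\ell$ is the first point at distance more than $50t^2$ from $j_0$.

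Some point of this chain is at distance more than $6t$ from $S$. If not, then by~\ref{S1} the whole chain lies within distance $6t$ of at most $t$ elements of $S$. The numbers $\dist(j_0,j_i)$ then lie in at most $t$ intervals of length $12t$. They start at zero and change by at most $30t$ per step, so they never exceed $42t^2$. This is a contradiction.

Let $j_i$ be such a point. Since $\omega_{j_i}\ge\mu$, there is an atom $a'$ with $j_i\in D_{a'}$ and $|g_{a'}|\ge\mu$. Its location is more than $4t$ from $S$, so $|\nu_{a'}|=|g_{a'}|$ by~\eqref{eq:support}. Thus
\[
\norm{\m H\m e_W}\le\kappa(|\nu_a|+|\nu_{a'}|),
\]
where the second term is omitted if $\mu=0$.

Both atoms are located within distance $100t^2$ of $j_0$, and different components $W$ have different points $j_0\in S$. By~\ref{S1}, at most $2t$ of all the selected atoms are located in any ball of radius $12t$. Hence~\eqref{eq:noise} proves~\eqref{eq:lost}.

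\textbf{Step 3: The data for refitting are accurate.}
For a region $\Omega$, define
\[
\m e^\Omega=\sum_{W\subseteq\Omega}\m e_W,\qquad
\delta_\Omega=\max_{a:D_a\subseteq\Omega}\bigl|d_a-\ip{\m u_a}{\m H\m e^\Omega}\bigr| .
\]
Let $\mathcal W_\Omega$ be the set of components $W$ with $\dist(W,\Omega)\le1$. Fix $a$ with $D_a\subseteq\Omega$. Since $\m K\m w=\boldsymbol\nu+\m K\m w^*$, we have $d_a=\nu_a+\sum_{W\in\mathcal W_\Omega}\gamma_W$, where
\[
\gamma_W=\mathbf 1_{\{\dist(W,D_a)\le1\}}\ip{\m u_a}{\m r_W}+\sum_{Y\subseteq W\cap Z_\Omega}\ip{\m u_a}{\m H\m z_Y}.
\]
Using $\m H\m e_W=\m r_W+\sum_{Y\subseteq W}\m H\m z_Y$, this can be rewritten as
\[
\ip{\m u_a}{\m H\m e_W}-\gamma_W=\mathbf 1_{\{\dist(W,D_a)\ge2\}}\ip{\m u_a}{\m r_W}+\sum_{Y\subseteq W\setminus Z_\Omega}\ip{\m u_a}{\m H\m z_Y}.
\]
The first term on the right is at most $\tau\norm{\m r_W}$ in absolute value, by Lemma~\ref{lem:graph}. The last sum is empty if $W\subseteq\Omega$. In general, each of its sets $Y$ is at distance at least two from $D_a$. By Lemma~\ref{lem:graph} and~\eqref{eq:riesz}, its absolute value is at most
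\[
\tau\kappa\norm{\m H\m z_W}\le\tau\kappa\bigl(\norm{\m H\m e_W}+\norm{\m r_W}\bigr).
\]
Since $\tau\kappa\le1$, we obtain
\[
\delta_\Omega\le\max_{a:D_a\subseteq\Omega}|\nu_a|+2\tau\kappa\sum_{W\in\mathcal W_\Omega}\norm{\m r_W}+2\sum_{W\in\mathcal W_\Omega,\ W\not\subseteq\Omega}\norm{\m H\m e_W}.
\]
Regions are more than $30t$ apart. Hence the families $\mathcal W_\Omega$ are disjoint, every component in the last sum is lost, and~\eqref{eq:noise} applies with $k=1$ to the atoms attaining the maxima. Summing over the regions and using~\eqref{eq:lost} gives
\begin{equation}\label{eq:delta}
\sum_\Omega\delta_\Omega\lesssim\tau E .
\end{equation}

\textbf{Step 4: The new error.}
By~\ref{S1} and~\ref{S2}, $S\cap\Omega$ is an independent set of size at most $t$. Thus $\m e^\Omega$ is a candidate in~\eqref{eq:fit}, and
\[
\bigl|\ip{\m u_a}{\m H(\m e^\Omega-\m z^\Omega)}\bigr|\le2\delta_\Omega\quad\text{whenever }D_a\subseteq\Omega .
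\]
Let $X_1,X_2,\dots$ be the components of $F^\Omega\cup(S\cap\Omega)$, a set of size at most $2t$. Put $\m v_i=\m H(\m e^\Omega-\m z^\Omega)_{X_i}$, and number the components so that $\m v_1$ has the largest norm. Testing against the atoms with $D_a=X_1$, and using~\eqref{eq:basis} and Lemma~\ref{lem:graph}, gives
\[
\norm{\m v_1}\le\kappa\bigl(2\delta_\Omega+2t\tau\norm{\m v_1}\bigr).
\]
Since $2t\kappa\tau\le1/2$, it follows that $\sum_i\norm{\m v_i}\le8t\kappa\,\delta_\Omega$.

Finally,
\[
\m e-\m z^+=\sum_\Omega(\m e^\Omega-\m z^\Omega)+\sum_{W\text{ lost}}\m e_W .
\]
Split each term of the first sum along the sets $X_i$, and each term of the second along the components of $S\cap W$. Every resulting piece is supported within one component of $S\cup Z^+$. The triangle inequality, together with~\eqref{eq:riesz}, \eqref{eq:lost} and~\eqref{eq:delta}, now gives
\[
\operatorname{err}(Z^+,\m z^+)\le8t\kappa\sum_\Omega\delta_\Omega+\kappa\sum_{W\text{ lost}}\norm{\m H\m e_W}\lesssim\tau E .\qedhere
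\]
\end{proof}

\subsection{Random sets are good}

We use the contraction principle in the following form (see~\cite[Chapter~4]{LT91} or~\cite[Section~6.7]{Ver18}). If $\mathcal T\subseteq\R^m$ is bounded and $\zeta_1,\dots,\zeta_m$ are independent uniform signs, then
\begin{equation}\label{eq:contraction}
\E\sup_{\m x\in\mathcal T}\sum_j\zeta_j|x_j|\le\E\sup_{\m x\in\mathcal T}\sum_j\zeta_jx_j .
\end{equation}
We also use a standard consequence of Bernstein's inequality. Suppose that each of $M\ge2$ random variables is a sum of independent centered terms bounded by $\sigma$, with total variance at most $v$. Then the expected maximum of their absolute values is $O(\sqrt{v\log M}+\sigma\log M)$.

\begin{lemma}\label{lem:good}
If $\beta\le m^{-\epsilon}$, then a $\beta$-random set is good with probability at least $1-m^{-\epsilon/9}$.
\end{lemma}

\begin{proof}
Subsets of good sets are good, so we may assume that $\beta=m^{-\epsilon}$. We use~\eqref{eq:Q} and $\epsilon t\ge5$ throughout. A fixed set of size $k$ contains more than $t$ elements of $S$ with probability at most $(\beta k)^{t+1}$. Hence~\ref{S1} fails with probability at most $m(\beta Q)^{t+1}\le1/m$.

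\textbf{Step 1: Independence.}
By Lemma~\ref{lem:thin}, $S$ is dependent with probability at most $2\beta/p\le2m^{-0.99\epsilon}$. Next, take a maximal family of pairwise disjoint dependent sets of size at most $2t$, and suppose that it has $\ell$ members. Erasure tolerance gives $(1-p^{2t})^\ell\ge1/2$, so $\ell\le p^{-2t}$. By maximality, their union meets every dependent set of size at most $2t$.

At most $2tp^{-2t}N\le Q$ vertices lie within distance $2t$ of this union. If $S$ avoids them, then the second part of~\ref{S2} holds. This fails with probability at most $\beta Q\le m^{-0.99\epsilon}$.

\textbf{Step 2: The larger nonlocal correlations.}
Put $\sigma=\beta^{1/4}$, and write
\[
\m U^\tran\m U=\m K+\m K'+\m K'',
\]
where $\m K'$ contains the entries of $\m U^\tran\m U-\m K$ that exceed $\sigma$ in absolute value, and $\m K''$ contains the rest. For $\m v\in\Null(\m U)$ we have $\m K\m v=-\m K'\m v-\m K''\m v$. Let $\mathcal A_j$ be the set of atoms located within distance $12t$ of $j$.

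By Lemma~\ref{lem:graph}, the entries of $\m K'$ are at most $\tau$ in absolute value. By~\eqref{eq:frame}, each of its columns has at most $Q/\sigma^2$ nonzero entries. Thus, for each $b\in\mathcal A$, at most $Q^2/\sigma^2$ indices $j$ have $K'_{ab}\ne0$ for some $a\in\mathcal A_j$. Except with probability
\[
mQ\,(\beta Q^2/\sigma^2)^{t+1}\le m^{1.01-0.48\epsilon t}\le1/m,
\]
at most $t$ of these indices belong to $S$, for every $b$. In that case, for all $\m v$,
\begin{equation}\label{eq:large}
\sum_{j\in S}\max_{a\in\mathcal A_j}|(\m K'\m v)_a|\le\sum_b|v_b|\sum_{j\in S}\max_{a\in\mathcal A_j}|K'_{ab}|\le t\tau\norm{\m v}_1 .
\end{equation}

\textbf{Step 3: The smaller nonlocal correlations.}
Let $\mathcal V=\{\m v\in\Null(\m U):\norm{\m v}_1\le1\}$, and let $\xi_j$ be the indicator of $j\in S$. Enumerate each $\mathcal A_j$ as $a_1(j),a_2(j),\dots$. Fix $i\le Q$, and put $\phi_j(\m v)=(\m K''\m v)_{a_i(j)}$. Terms with $i>|\mathcal A_j|$ are taken to be zero. Each atom occurs as $a_i(j)$ for at most $Q$ values of $j$.

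The columns of $\m K$ and $\m K'$ have $\ell_1$ norms at most $Q$ and $Q/\sigma^2$, respectively. For $\m v\in\mathcal V$ we have $\m K''\m v=-(\m K+\m K')\m v$, and therefore
\[
\sum_j|\phi_j(\m v)|\le Q\norm{\m K''\m v}_1\le2Q^2/\sigma^2 .
\]
Centering the $\xi_j$, symmetrizing, and applying~\eqref{eq:contraction} conditionally on $S$ gives
\begin{align*}
\E\sup_{\m v\in\mathcal V}\sum_j\xi_j|\phi_j(\m v)|
&\le\frac{2\beta Q^2}{\sigma^2}+2\,\E\sup_{\m v\in\mathcal V}\sum_j\zeta_j\xi_j\phi_j(\m v)\\
&\le2\sqrt\beta\,Q^2+2\,\E\max_{b\in\mathcal A}\Bigl|\sum_j\zeta_j\xi_jK''_{a_i(j),b}\Bigr| .
\end{align*}
For each $b$, the terms in the last sum are independent, centered and bounded by $\sigma$. By~\eqref{eq:frame}, their total variance is at most $\beta Q^2$. Since $|\mathcal A|\le m^2$, the right-hand side is $O(Q^2\beta^{1/4}\log m)$. Summing over $i\le Q$, we obtain
\[
\E\sup_{\m v\in\mathcal V}\sum_{j\in S}\max_{a\in\mathcal A_j}|(\m K''\m v)_a|=O(Q^3\beta^{1/4}\log m).
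\]
By Markov's inequality, the supremum exceeds $\tau$ with probability $O(m^{-\epsilon/5})$. If it is at most $\tau$, then~\eqref{eq:large} yields~\ref{S3}.

The failure probabilities add up to $O(m^{-\epsilon/5})$, which is at most $m^{-\epsilon/9}$ when $C_0$ is large enough.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:final}

The preprocessing does not depend on $S$ or on the measurements. By Lemma~\ref{lem:good}, with probability at least $1-1/m-m^{-\epsilon/9}\ge1-m^{-\epsilon/10}$, it succeeds and $S$ is good. We show that on this event the algorithm is correct for every $\m e$ supported on $S$.

Since $S$ is independent, $\m e$ is the only vector supported on $S$ with $\m H\m e=\m y$. By Cramer's rule and Hadamard's inequality, we can compute from $\m H$ and $\m y$ a polynomially bounded integer $B$ such that:
\begin{enumerate}[label=(\roman*)]
\item every column of $\m H$ has norm at most $2^B$;
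\item every submatrix formed by an independent set of columns has least singular value at least $2^{-B}$;
\item every nonzero entry of $\m e$ has absolute value in $[2^{-B},2^B]$.
\end{enumerate}
The initial state $(\emptyset,\m 0)$ therefore has error at most $m4^B$.

After each iteration, round the coordinates of $\m z^+$ in $Z^+$ to multiples of $2^{-3B-4-\lceil\log_2m\rceil}$, keeping $Z^+$ unchanged. This increases the error by at most $4^{-B-2}\le E/4$. By Lemma~\ref{lem:contract}, the bound $\operatorname{err}(Z,\m z)\le E$ remains valid when $E$ is halved.

Every component $W$ of $S\cup Z$ is independent. This follows from~\ref{S2} if $W$ meets $S$, and from the definition of a state otherwise. Thus, at every stage,
\begin{equation}\label{eq:inf}
\norm{\m e-\m z}_\infty\le2^B\operatorname{err}(Z,\m z)\le2^BE .
\end{equation}
In particular, the rounded iterates have polynomial bit length. The loop runs $O(B+\log m)$ times, and each pass solves polynomially many linear programs of polynomial size. None of the exponents depends on $p$ or $\epsilon$. Outside the successful event, we stop the algorithm if a linear program is infeasible or this time bound is exceeded.

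At termination, \eqref{eq:inf} gives $\norm{\m e-\m z}_\infty\le2^{-B-2}$. By~(iii), the set $I$ in Algorithm~\ref{alg:main} is exactly $\{j:e_j=0\}$. Its complement is contained in the independent set $S$, so the rows of $\m A$ in $I$ have rank $n$. The equations in $I$ are correct, and their unique solution is $\m x^*$. \qed

\section{Conclusion and future directions}\label{sec:conclusion}

We showed that tolerance to random erasures at rate $m^{-o(1)}$ implies polynomial-time correction of $m^{1-o(1)}$ randomly located corruptions. For this noise model, neither good conditioning nor a trusted block of equations is needed, even when the system is almost square. Near-dependencies among the equations can be arbitrarily strong, but in a suitable inner product they are local, and a random set meets them only in small clusters.

The main open problem is to replace $m^{1-o(1)}$ by a constant fraction of $m$. Our proof uses one bound $t$ for the sizes of all clusters, and pays $\exp(t^{O(1)})$ for the size of their neighborhoods. At constant density, rare clusters of logarithmic size appear, so the neighborhoods would have to adapt to the individual cluster. It would also be useful to allow much smaller erasure rates $p$, which would cover wide dictionaries in compressed sensing. Finally, it would be interesting to know whether the linear program~\eqref{eq:lp} can be replaced by inexpensive row-action steps, which would give a subspace constrained Kaczmarz method that learns its own trusted block.

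\begin{thebibliography}{GGOW18}
\bibitem[Ale03]{Ale03} M. Alekhnovich. More on average case vs approximation complexity. \emph{FOCS}, 2003.
\bibitem[AK95]{AK95} E. Amaldi and V. Kann. The complexity and approximability of finding maximum feasible subsystems of linear relations. \emph{Theoret. Comput. Sci.} 147 (1995), 181--210.
\bibitem[Bar98]{Bar98} F. Barthe. On a reverse form of the Brascamp--Lieb inequality. \emph{Invent. Math.} 134 (1998), 335--361.
\bibitem[BH13]{BH13} S. Bravyi and J. Haah. Quantum self-correction in the 3D cubic code model. \emph{Phys. Rev. Lett.} 111 (2013), 200501.
\bibitem[CT05]{CT05} E. J. Cand\`es and T. Tao. Decoding by linear programming. \emph{IEEE Trans. Inform. Theory} 51 (2005), 4203--4215.
\bibitem[CMS25]{CMS25} G. Chandrasekaran, R. Meka and K. Stavropoulos. Sparse linear regression is easy on random supports. arXiv:2511.06211, 2025.
\bibitem[DPT21]{DPT21} I. Diakonikolas, J. Park and C. Tzamos. ReLU regression with Massart noise. \emph{NeurIPS}, 2021. arXiv:2109.04623.
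\bibitem[For02]{For02} J. Forster. A linear lower bound on the unbounded error probabilistic communication complexity. \emph{J. Comput. System Sci.} 65 (2002), 612--625.
\bibitem[GGOW18]{GGOW18} A. Garg, L. Gurvits, R. Oliveira and A. Wigderson. Algorithmic and optimization aspects of Brascamp--Lieb inequalities, via operator scaling. \emph{Geom. Funct. Anal.} 28 (2018), 100--145.
\bibitem[HNRS22]{HNRS22} J. Haddock, D. Needell, E. Rebrova and W. Swartworth. Quantile-based iterative methods for corrupted systems of linear equations. \emph{SIAM J. Matrix Anal. Appl.} 43 (2022), 605--637.
\bibitem[HM13]{HM13} M. Hardt and A. Moitra. Algorithms and hardness for robust subspace recovery. \emph{COLT}, 2013.
\bibitem[KT00]{KT00} J. Katz and L. Trevisan. On the efficiency of local decoding procedures for error-correcting codes. \emph{STOC}, 2000.
\bibitem[LT91]{LT91} M. Ledoux and M. Talagrand. \emph{Probability in Banach Spaces}. Springer, 1991.
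\bibitem[LR24]{LR24} J. Lok and E. Rebrova. A subspace constrained randomized Kaczmarz method for structure or external knowledge exploitation. \emph{Linear Algebra Appl.}, 2024. arXiv:2309.04889.
\bibitem[Pra62]{Pra62} E. Prange. The use of information sets in decoding cyclic codes. \emph{IRE Trans. Inform. Theory} 8 (1962), 5--9.
\bibitem[SHR26]{SHR26} S. Shvaiko, L. Huang and E. Rebrova. Quantile randomized Kaczmarz algorithm with whitelist trust mechanism. arXiv:2602.12483, 2026.
\bibitem[SR26]{SR26} S. Shvaiko and E. Rebrova. Beyond the error horizon: averaged quantile Kaczmarz methods for corrupted and noisy linear systems. arXiv:2611.21926, 2026.
\bibitem[Ste23]{Ste23} S. Steinerberger. Quantile-based random Kaczmarz for corrupted linear systems of equations. \emph{Inf. Inference} 12 (2023), 448--465.
\bibitem[Tal90]{Tal90} M. Talagrand. Embedding subspaces of $L_1$ into $\ell_1^N$. \emph{Proc. Amer. Math. Soc.} 108 (1990), 363--369.
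\bibitem[Tro08]{Tro08} J. A. Tropp. On the conditioning of random subdictionaries. \emph{Appl. Comput. Harmon. Anal.} 25 (2008), 1--24.
\bibitem[Ver18]{Ver18} R. Vershynin. \emph{High-Dimensional Probability}. Cambridge University Press, 2018.
\end{thebibliography}

\end{document}
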